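\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{ex}[theorem]{Example}

\def\Aut{\textup{Aut}}
\def\Ker{\textup{Ker}}
\def\Fil{\textup{Fil}}
\def\rk{\textup{rk}}
\def\WW{\mathbb W}
\def\fS{\mathfrak S}

\begin{document}
\title[On lifting automorphisms of K3 surfaces]{On lifting automorphisms of finite order of K3 surfaces in odd characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\noindent
{\bf ABSTRACT.} Let $X$ be a K3 surface over an algebraically closed field $k$ of odd characteristic $p$. We prove the analogue for $X$ of the Oort conjecture for curves: if $g$ is an automorphism of $X$ of order $p^nm$ with $p\nmid m$, then the pair $(X,g)$ has a smooth projective lift to $W(k)[\zeta_{p^n}]$. No tameness is assumed and $X$ may be supersingular. More generally, a finite group of automorphisms of $X$ whose $p$-Sylow subgroup is central and cyclic of order $p^n$ lifts to this ring, unless it is one of the exceptional tame symplectic groups of Dolgachev and Keum, which do not lift at all. Examples show that neither centrality nor cyclicity can be omitted and that in general the ring cannot be made smaller.

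\bigskip\noindent
{\bf KEY WORDS:} automorphism, crystalline cohomology, display, K3 surface, lattice, lift, and wild action.

\bigskip\noindent
{\bf MSC 2020: 11H56, 14D15, 14F30, 14G17, 14J28, and 14J50.}

\section{Introduction}\label{S1}

We fix an odd prime $p$ and an algebraically closed field $k$ of characteristic $p$. Let $W:=W(k)$, let $K:=W[\frac1p]$, and let $\sigma$ be the Frobenius automorphism of $W$. For $n\ge 0$ let $R_n:=W[\zeta_{p^n}]$, where $\zeta_{p^n}$ is a root of unity of order $p^n$; so $R_0=W$.

Let $X$ be a K3 surface over $k$, let $N$ be its N\'eron--Severi lattice, and let $G$ be a finite subgroup of $\Aut(X)$. It acts on cohomology through $g\mapsto (g^{-1})^*$. A group of automorphisms is \emph{symplectic} if it fixes the global $2$-forms. A finite group or an element of it is \emph{tame} if its order is prime to $p$ and is \emph{wild} otherwise.

\begin{definition}\label{D1}
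Let $R$ be a discrete valuation ring which is a finite extension of $W$. We say that $(X,G)$ lifts to $R$ if there exists a smooth projective $R$-scheme $\mathcal X$ with an action of $G$ whose special fiber is $G$-equivariantly isomorphic to $X$.
\end{definition}

{\bf Motivation.} A smooth projective curve over $k$ lifts to characteristic $0$ together with any one automorphism of finite order. This is the Oort conjecture, proved for order $p$ in \cite{SOS} and in general in \cite{OW} and \cite{Po}. K3 surfaces also lift to characteristic $0$ by \cite{De}, and one asks which of their automorphisms lift with them (see \cite{EO}, \cite{J}, and \cite{Ke}, Rmk.\ 1.3). Some automorphisms of infinite order do not lift by \cite{EO}, and some finite groups do not lift by \cite{DK2}. Our main result answers the question for a single automorphism of finite order.

\begin{theorem}\label{T1}
If $g\in\Aut(X)$ has order $p^nm$ with $p\nmid m$, then $(X,\langle g\rangle)$ lifts to $R_n$.
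\end{theorem}

An automorphism of order $p$ is always symplectic in characteristic $p$, but its lifts need not be. For instance, order $11$ occurs for $p=11$ (see \cite{DK3}), while finite symplectic automorphisms in characteristic $0$ have order at most $8$. This is why ramified rings are needed.

{\bf The groups considered.} Until the end of Section \ref{S8} we assume that
$$G=P\times T,$$
where $P=\langle s\rangle$ is cyclic of order $p^n$ with $n\ge 0$ and $T$ is an arbitrary tame group.

\begin{definition}\label{D2}
We call $(X,G)$ exceptional if $n=0$, $G$ is symplectic, $X$ is supersingular, and $\rk(N^G)\le 2$.
\end{definition}

Exceptional pairs were found and studied in \cite{DK2}. Their groups are never cyclic, so Theorem \ref{T1} is a special case of the next one.

\begin{theorem}\label{T2}
For $G=P\times T$ as above we have:

\medskip
{\bf (1)} If $(X,G)$ is not exceptional, then it lifts to $R_n$.

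\smallskip
{\bf (2)} If $(X,G)$ is exceptional, then it lifts to no $R$.

\smallskip
{\bf (3)} If $|P|\ge 7$, then the lift in part (1) can be chosen so that $P$ acts faithfully on $H^0(\mathcal X,\Omega^2_{\mathcal X/R_n})$.
\end{theorem}

\begin{corollary}\label{C1}
Let $g\in\Aut(X)$ have finite order and let $l\ne p$ be a prime. Then there exists an automorphism of the same order of a complex projective K3 surface whose characteristic polynomial on $H^2$ equals that of $g$ on $H^2_{\textup{\'et}}(X,\mathbb Q_l)$.
\end{corollary}

Keum found by a case analysis that for $p\ge 5$ every finite order that occurs in characteristic $p$ also occurs over $\mathbb C$, and he expected the same for $p=3$ (see \cite{Ke}, Sect.\ 1). Corollary \ref{C1} gives a common reason for all odd $p$. We do not treat $p=2$: both the deformation theory we quote and our lattice arguments require $p$ to be odd.

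{\bf The method.} Let $H:=H^2_{\textup{crys}}(X/W)$ and let $F\subset H/pH$ be the line of global $2$-forms. If $n\ge 1$, then the subgroup of $P$ of order $p$ defines two sublattices of $H$, the fixed one and its orthogonal complement. A comparison of discriminants under Frobenius shows that $F$ lies in the reduction of at least one of them. If it lies in the reduction of the complement, we deform the Frobenius of $H$ by an explicit isometry that commutes with $G$. This produces a lift to $R_n$ on which $s$ multiplies $2$-forms by $\zeta_{p^n}$. Otherwise we show that $|P|\in\{1,3,5\}$ and we lift to $W$. In this second case the work lies in keeping a polarization.

{\bf On prior works.} Automorphisms of ordinary K3 surfaces extend to the canonical lift (see \cite{Sr}, Thm.\ 4.5). The closest earlier work is Jang's \cite{J}. He lifts to $W$ the automorphisms of K3 surfaces of finite height that act tamely on the transcendental part of $H$. He also lifts the tame automorphisms of supersingular K3 surfaces, except for the symplectic ones in Artin invariant $1$. Section \ref{S6} follows his approach and, in finite height, uses the lifts preserving $N$ of \cite{NO} and \cite{LM}.

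In finite height, lifts to ramified rings can be obtained from lifts of the formal Brauer group (see \cite{NO}, \cite{IIK}, and \cite{In}). That construction is not available for supersingular surfaces. Wild automorphisms are studied in \cite{DK1}, \cite{DK2}, \cite{DK3}, and \cite{Ke}, but we know of no earlier general lifting theorem for them on supersingular surfaces.

Our main tool is Lau's deformation theorem \cite{La2}, which builds on \cite{LZ}. The strategy of lifting a K3 surface by writing down its display is that of \cite{In}. The passage from $W[[u]]$ to Zink's ring is the one used for $p$-divisible groups in \cite{La1}.

Sections \ref{S2} to \ref{S4} gather the required material on lattices, on the line $F$, and on displays. Section \ref{S5} constructs the ramified lifts and Sections \ref{S6} and \ref{S7} the unramified ones. The results above are deduced in Section \ref{S8}, and Section \ref{S9} shows that they are sharp.

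\section{Preliminaries on lattices and K3 surfaces}\label{S2}

A \emph{lattice} over an integral domain is a finite free module $L$ with a symmetric bilinear form $(\ ,\ )$ which is non-degenerate over the field of fractions. Its dual is $L^\vee$ and its extension to an algebra $S$ is $L_S$. It is \emph{unimodular} if $L^\vee=L$ and \emph{$p$-modular} if $pL^\vee=L$. If $g$ has prime order $l$ and acts on $L$, let
$$L_g:=\Ker(1+g+\cdots+g^{l-1}:L\rightarrow L).$$

For a $W$-module $L$ let $\overline L:=L/pL$. Let $L$ be a sublattice of a unimodular $W$-lattice which is a direct summand as a module. Then $\overline{L^\perp}=\overline L^{\perp}$, the orthogonal projection maps the ambient lattice onto $L^\vee$, and there is a canonical isomorphism $L^\vee/L\cong (L^\perp)^\vee/L^\perp$.

A \emph{hyperbolic pair} is a pair $e,f$ of isotropic vectors with $(e,f)=1$. For a unit $a$, let $\mu_{e,f}(a)$ be the isometry that multiplies $e$ by $a$, multiplies $f$ by $a^{-1}$, and fixes $\{e,f\}^\perp$.

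\begin{lemma}\label{L1}
Let $S$ be $W$ or $W[[u]]$. Let $x,z$ be vectors in an $S$-lattice such that $(x,z)=1$ and $(x,x)$ is not a unit. Then $Sx+Sz$ contains a hyperbolic pair $e,f$ with $e=x+cz$ and $c\in (x,x)S$.
\end{lemma}

\begin{proof}
Hensel's Lemma gives $c\in (x,x)S$ with $(x,x)+2c+c^2(z,z)=0$. Then $(e,z)$ is a unit. With $z':=(e,z)^{-1}z$, we take $f:=z'-\frac12(z',z')e$.
\end{proof}

{\bf The crystal.} The cup product makes $H$ a unimodular $W$-lattice of rank $22$, and $F$ is an isotropic line in $\overline H=H^2_{dR}(X/k)$. Let $\varphi$ be $p^{-1}$ times the crystalline Frobenius of $H_K$. It is a $\sigma$-linear bijection that commutes with $G$, and $(\varphi x,\varphi y)=\sigma((x,y))$.

Let $H_F$ be the inverse image in $H$ of $F^\perp$. Let $x\in H$ reduce to a generator of $F$ and satisfy $(x,x)\in p^2W$. The Kneser neighbor
$$H':=H_F+Wp^{-1}x$$
does not depend on $x$. It is unimodular and $H\cap H'=H_F$. For each $z\in H'\setminus H$, the vector $pz$ lies in $H$ and reduces to a generator of $F$. If $e,f$ is a hyperbolic pair in $H$ and $e$ reduces to a generator of $F$, then $H'=\mu_{e,f}(p)^{-1}H$.

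By Mazur's theorem, the Hodge filtration is the reduction of the filtration by divisibility of Frobenius (see \cite{Og}, Sect.\ 1). This gives $\varphi(H')\subset H$. As both lattices are unimodular,
\begin{equation}\label{EQ1}
\varphi(H')=H.
\end{equation}

We use the following known results.

\begin{fact}\label{F1}
{\bf (1)} The first Chern class embeds $N\otimes\mathbb Z_p$ isometrically in $H^{\varphi=1}$ with torsion free cokernel (see \cite{De} and \cite{Og}, Sect.\ 1).

\smallskip
{\bf (2)} If $X$ is supersingular, then $\rk(N)=22$ by \cite{MP}, so $N\otimes\mathbb Z_p=H^{\varphi=1}$. Moreover, $pN^\vee\subset N$ by \cite{A}.

\smallskip
{\bf (3)} If $X$ has finite height, then $H=D\oplus D'$, where the slopes of $\varphi$ are positive on $D_K$ and non-positive on $D'_K$. We have $F\subset\overline D$, and $D$ is totally isotropic and orthogonal to $N$ (see \cite{Ka}, Thm.\ 1.6.1 and \cite{NO}).
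\end{fact}

As $X$ has no non-zero vector fields, an automorphism of $X$ has at most one extension to a given formal deformation. So if every element of $G$ extends, then the action of $G$ extends. If an ample line bundle also extends, then Grothendieck's existence theorem gives a lift as in Definition \ref{D1}.

\begin{fact}\label{F2}
{\bf (1)} The Hodge filtration defines a bijection from the formal deformations of $X$ over $W$ onto the isotropic direct summands $\mathcal F\subset H$ of rank $1$ that lift $F$. An automorphism extends if and only if it preserves $\mathcal F$. A line bundle extends if and only if its class is orthogonal to $\mathcal F$ (see \cite{Og}, Sects.\ 1 and 2, \cite{J}, and \cite{LZ}).

\smallskip
{\bf (2)} For a formal deformation $\mathfrak X$ of $X$ over $R_n$ there is a functorial isomorphism $H\otimes_WR_n[\frac1p]\cong H^2_{dR}(\mathfrak X/R_n)[\frac1p]$. If the class of a line bundle on $X$ maps to zero in $H^2(\mathfrak X,\mathcal O_{\mathfrak X})[\frac1p]$, then a positive power of this line bundle extends to $\mathfrak X$ (see \cite{BO}, Cor.\ 2.5 and Thm.\ 3.8).
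\end{fact}

\begin{fact}\label{F3}
{\bf (1)} A symplectic automorphism $g$ of finite order of a complex K3 surface $Y$ has order at most $8$. If its order is a prime $l$, then $\Omega_l:=H^2(Y,\mathbb Z)_g$ lies in the N\'eron--Severi lattice, is negative definite, and has no vector of square $-2$. For $l=2,3,5,7$ its rank is $8,12,16,18$ (respectively), and $\Omega_l^\vee/\Omega_l$ has order $l^{\rk(\Omega_l)/(l-1)}$. Also, $\Omega_2\cong E_8(-2)$ (see \cite{Ni} and \cite{GS}).

\smallskip
{\bf (2)} A tame symplectic automorphism of $X$ has order at most $8$. It has the same eigenvalues on $H$ as a complex symplectic automorphism of that order. In particular, its fixed sublattice has rank at least $4$ (see \cite{DK2}, Thm.\ 3.3 and Prop.\ 4.1 and \cite{Ke}, Sect.\ 2).
\end{fact}

In Fact \ref{F3}(1), the group $\Omega_l^\vee/\Omega_l$ is also the discriminant group of the fixed lattice, so $g$ acts trivially on it. By comparing indices we get
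\begin{equation}\label{EQ2}
\Omega_l=(g-1)\Omega_l^\vee.
\end{equation}

\begin{lemma}\label{L2}
Let $g\in\Aut(X)$ have prime order $l$, possibly equal to $p$. Suppose that $(X,\langle g\rangle)$ has a lift $\mathcal X$ to $W$ on which $g$ is symplectic. Then $l\le 7$, we have an equivariant isometry $N_g\cong\Omega_l$, and $\rk(H_g)=\rk(\Omega_l)$.
\end{lemma}

\begin{proof}
Fact \ref{F3}(1) applies to the geometric generic fiber of $\mathcal X$, whose N\'eron--Severi lattice embeds equivariantly in $N$. The line $\mathcal F$ of $\mathcal X$ lies in $H^g$ and so it is orthogonal to $N_g$. Hence all of $N_g$ lifts by Fact \ref{F2}(1), and $N_g\cong\Omega_l$. The last assertion holds as $H=H^2_{dR}(\mathcal X/W)$.
\end{proof}

\begin{lemma}\label{L3}
The isometry $g$ of $\Omega_3$ is not the cube of an isometry.
\end{lemma}

\begin{proof}
We view $L:=\Omega_3(-1)$ as a module of rank $6$ over the Eisenstein integers $\mathbb Z[\omega]$, with $\omega$ acting as $g$. Its form is the trace of a unique positive definite hermitian form. This hermitian form is unimodular by Equation (\ref{EQ2}), and it has no vector of norm $1$ as $L$ has no vector of square $2$. By \cite{F}, the only such hermitian lattice of rank $6$ is the Coxeter--Todd lattice. Its unitary group is the complex reflection group $G_{34}$ (see \cite{CS}), whose degrees are $6,12,18,24,30,42$.

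An isometry whose cube is $g$ commutes with $g$, so it is an element of $G_{34}$ whose cube is the scalar $\omega$. It has at most three eigenvalues on $\mathbb C^6$, all of order $9$. Thus one of its eigenspaces has dimension at least $2$. By \cite{Sp}, Thm.\ 3.4, this dimension is at most the number of degrees divisible by $9$, which is $1$. We reached a contradiction.
\end{proof}

\section{On the position of the Hodge line}\label{S3}

The next lemma underlies both of our constructions.

\begin{lemma}\label{L4}
Let $V$ be a non-degenerate subspace of $H_K$ with $\varphi(V)=V$, and let $L:=V\cap H$.

\medskip
{\bf (1)} If $F\not\subset\overline L$, then $F\perp\overline L$ and $\varphi(L)=L$. In particular, $L=L^{\varphi=1}\otimes_{\mathbb Z_p}W$.

\smallskip
{\bf (2)} If $F\perp\overline L$ and $x\in L$ reduces to a generator of $F$, then $(x,x)\in pW^\times$.
\end{lemma}

\begin{proof}
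Let $L':=V\cap H'$. We have $\varphi(L')=L$ by Equation (\ref{EQ1}), so the discriminants of $L$ and $L'$ have the same valuation. Therefore neither of these lattices strictly contains the other.

If $F\not\subset\overline L$, then $L'$ contains no element of $H'\setminus H$. Thus $L'\subset L$ and hence $L'=L$. This gives $\varphi(L)=L$ and $L\subset H\cap H'=H_F$. As $k$ is algebraically closed, $L$ has a basis fixed by $\varphi$. So part (1) holds.

In part (2) we have $(x,x)\in pW$ as $F$ is isotropic, and we have $L\subset V\cap H_F\subset L'$. If $(x,x)\in p^2W$, then $p^{-1}x\in L'\setminus L$, which is impossible. So part (2) holds.
\end{proof}

If $n\ge 1$, let $\Phi$ be the $p^n$-th cyclotomic polynomial and let
$$s_0:=s^{p^{n-1}},\qquad M:=H_{s_0}=\Ker(\Phi(s):H\rightarrow H).$$
If $n=0$, let $s_0:=1$ and $M:=0$. In both cases $M^\perp=H^{s_0}$.

\begin{definition}\label{D3}
The action of $G$ is of cyclotomic type if $F\subset\overline M$, and of invariant type otherwise.
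\end{definition}

The type depends only on $\langle s_0\rangle$. For an action of invariant type, Lemma \ref{L4}(1) gives
\begin{equation}\label{EQ3}
F\subset\overline{H^{s_0}},\qquad F\not\perp\overline{H^{s_0}},\qquad M=M^{\varphi=1}\otimes_{\mathbb Z_p}W.
\end{equation}

The group $P$ acts trivially on $F$. Let $\theta:T\rightarrow W^\times$ be the Teichm\"uller lift of the character of $T$ on $F$. For a $T$-stable submodule $L$ of $H$, let $L^\theta$ be the submodule on which $T$ acts by $\theta$. As $T$ is tame, $L^\theta$ is a direct summand of $L$ whose formation commutes with reduction modulo $p$. It is orthogonal to every isotypic component of $H$ other than $H^{\theta^{-1}}$.

\section{On displays}\label{S4}

In this section and the next, $n\ge 1$, $R:=R_n$, $\zeta:=\zeta_{p^n}$, and $\mathfrak m$ is the maximal ideal of $R$. For a local Artin ring $S$ with residue field $k$, let $\WW(S)\subset W(S)$ be Zink's ring and let $\underline{\WW}(S)$ be its frame (see \cite{La2}, Sect.\ 2.1). The following theorem is \cite{La2}, Thms.\ 1.0.2 and 8.2.1, in the form recalled in \cite{In}, Thm.\ 2.23. The display in it was constructed in \cite{LZ}.

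\begin{theorem}[{\bf Langer--Zink, Lau}]\label{T3}
Let $Y$ be a K3 surface over $S$. Then $H^2_{\textup{crys}}(Y/\WW(S))(1)$ with its cup product is, functorially, an orthogonal display of type $(1,0,\ldots,0,-1)$ over $\underline{\WW}(S)$ whose Hodge filtration is that of $H^2_{dR}(Y/S)$. For a surjection $S'\rightarrow S$ of local Artin rings, this gives an equivalence between the category of deformations of $Y$ to $S'$ and the category of deformations of its orthogonal display to $\underline{\WW}(S')$.
\end{theorem}

Let $\WW:=\varprojlim_i\WW(R/\mathfrak m^i)\subset W(R)$. It is a local $W$-algebra without $p$-torsion. It has a Frobenius endomorphism $\sigma$ and surjects onto both $R$ and $W$. The ideal $I:=\Ker(\WW\rightarrow R)$ is the image of the Verschiebung, so $\sigma(I)\subset p\WW$ and $I^2=pI$. We let $G$ act on $H_\WW=H\otimes_W\WW$ through $H$.

\begin{proposition}\label{P1}
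Let $e,f$ be a hyperbolic pair in $H_\WW$ and let $\widetilde\varphi$ be a $\sigma$-linear endomorphism of $H_\WW[\frac1p]$. We make three assumptions.

\medskip
{\bf (a)} The map $\widetilde\varphi\circ\mu_{e,f}(p)^{-1}$ restricts to a $\sigma$-linear isometry $H_\WW\rightarrow H_\WW$.

\smallskip
{\bf (b)} The base change of $\widetilde\varphi$ via $\WW\rightarrow W$ is $\varphi$, and $e$ reduces to a generator of $F$.

\smallskip
{\bf (c)} The group $G$ commutes with $\widetilde\varphi$ and preserves the line $Re\subset H_R$.

\medskip
Then the action of $G$ extends to a formal deformation $\mathfrak X$ of $X$ over $R$ such that $H^0(\mathfrak X,\Omega^2_{\mathfrak X/R})\cong Re$ as $R[G]$-modules.
\end{proposition}

\begin{proof}
We give $e$, $C:=\{e,f\}^\perp$, and $f$ the degrees $1$, $0$, and $-1$. The map in (a) has an invertible linearization as $H_\WW$ is unimodular. So it is a standard datum in the sense of \cite{La2}, Sect.\ 3.3, and it defines an orthogonal display $\mathcal D$ over $\WW$. As $\WW$ has no $p$-torsion, $\mathcal D$ is the filtration
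$$\Fil^j:=I^{j-1}e\oplus I^jC\oplus I^{j+1}f\qquad(j\in\mathbb Z)$$
together with the maps $p^{-j}\widetilde\varphi:\Fil^j\rightarrow H_\WW$. Here $I^j:=\WW$ for $j\le 0$.

Let $g\in G$. It preserves $\Fil^0=\{y\mid (y,e)\in I\}$ by (c). We write $ge=ae+c+bf$ with $a\in\WW^\times$, $c\in IC$, and $b\in I$. As $ge$ is isotropic, $2ab=-(c,c)\in I^2$ and thus $ge\in\Fil^1$. Hence $g$ preserves $\Fil^1=\WW e+I\,\Fil^0$ and $\Fil^j=I^{j-1}\Fil^1$ for $j\ge 2$. So $G$ acts on $\mathcal D$.

By (b), the base change of $\mathcal D$ to $k$ is the display of $X$ with its action of $G$. Theorem \ref{T3} gives compatible deformations $X_i$ of $X$ over the rings $R/\mathfrak m^i$ whose displays are the base changes $\mathcal D_i$ of $\mathcal D$. Composing the identification of the special fiber of $X_i$ with $g$ gives a second deformation of $X$, and the action of $g$ on $\mathcal D_i$ is an isomorphism between the displays of the two deformations. By full faithfulness it is induced by an automorphism of $X_i$ that extends $g$. We take $\mathfrak X:=(X_i)_i$. The assertion on $2$-forms follows by comparing the Hodge filtrations.
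\end{proof}

We will obtain $\widetilde\varphi$ from an isometry over a simpler ring. Let
$$\fS:=W[[u]],\qquad q:=1+u,\qquad E:=\Phi(q).$$
We identify $\fS/E\fS=R$ via $q\mapsto\zeta$. The value of $E$ at $u=0$ is $p$.

\begin{lemma}\label{L5}
Let $\gamma$ be an isometry of $H_\fS[\frac1E]$ such that $E\gamma$ maps $H_\fS$ to itself. Suppose that there exist $x_1,x_2\in H_\fS$, with non-zero images in $\overline H$, such that
$$E\gamma(y)\equiv (y,x_1)x_2\pmod{EH_\fS}\qquad\textup{for all}\; y\in H_\fS.$$
Then there exists a hyperbolic pair $e,f$ in $H_\fS$ such that $e\equiv x_1\pmod{EH_\fS}$ and $\gamma\circ\mu_{e,f}(E)^{-1}$ is an isometry of $H_\fS$.
\end{lemma}

\begin{proof}
As $\gamma^{-1}$ is the adjoint of $\gamma$, the map $E\gamma^{-1}$ preserves $H_\fS$ and $E\gamma^{-1}(y)\equiv (y,x_2)x_1$ modulo $E$. We choose $y_0$ with $(y_0,x_2)=1$ and put $x:=E\gamma^{-1}(y_0)$. Then $x\equiv x_1$ modulo $E$ and $(x,x)\in E^2\fS$. Lemma \ref{L1} gives a hyperbolic pair $e,f$ with $e\in x+E^2H_\fS$.

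Now $\gamma(E^{-1}e)\in y_0+E\gamma(H_\fS)\subset H_\fS$ and $\gamma(Ef)\in H_\fS$. If $y\in\{e,f\}^\perp$, then $E$ divides $(y,x_1)$ and so $\gamma(y)\in H_\fS$. Thus $\gamma\circ\mu_{e,f}(E)^{-1}$ maps the unimodular lattice $H_\fS$ isometrically into itself, and hence onto itself.
\end{proof}

\section{Actions of cyclotomic type}\label{S5}

\begin{proposition}\label{P2}
Suppose that the action is of cyclotomic type. Then there exist $\gamma$, $x_1$, and $x_2$ as in Lemma \ref{L5} such that $\gamma$ commutes with $G$, the vector $x_1$ reduces to a generator of $F$, and in $H_R$ we have $sx_1=\zeta x_1$ and $tx_1=\theta(t)x_1$ for all $t\in T$.
\end{proposition}

\begin{proof}
{\bf Step 1: a skew-hermitian form.} The ring $O:=W[P]/(\Phi(s))$ is a discrete valuation ring and $M$ is a free $O$-module. Let $a\mapsto a^*$ be the involution of $O$ over $W$ with $s^*=s^{-1}$. The element $\varpi:=s-s^{-1}$ is a uniformizer and $\varpi^*=-\varpi$. The different of $O$ over $W$ is $\varpi^dO$, where $d=p^{n-1}(n(p-1)-1)$ is odd. Let
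$$\lambda(a):=\textup{Tr}_{O[\frac1p]/K}(\varpi^{-d}a).$$
The pairing $(a,b)\mapsto\lambda(ab)$ is perfect on $O$, and $\lambda(a^*)=-\lambda(a)$.

For $y\in H$ and $z\in M$ we define $\langle y,z\rangle\in O$ by
$$\lambda(a\langle y,z\rangle)=(y,a^*z)\qquad\textup{for all}\; a\in O.$$
This pairing is $T$-invariant and $W[P]$-linear in $y$, and $\langle y,az\rangle=a^*\langle y,z\rangle$. If $y\in M$, then $\langle z,y\rangle=-\langle y,z\rangle^*$.

Let $\tau(a):=\lambda(p\varpi^{-1}a)$. Then $\tau(O)\subset W$ and $\tau(\varpi O)\subset pW$. Also $\tau(O)\not\subset pW$, as $p\varpi^{-1}\notin pO$ and the pairing on $O$ is perfect. So for $a\in O$, $\tau(a)$ is a unit if and only if $a$ is a unit.

By hypothesis there exists $x\in M^\theta$ that reduces to a generator of $F$. As $s$ acts trivially on $F$, each such $x$ has the form
$$x=p\varpi^{-1}v\qquad\textup{with}\qquad v\in M^\theta\setminus\varpi M.$$
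We have $\langle v,v\rangle=\varpi c$ with $c\in O$, because $\langle v,v\rangle^*=-\langle v,v\rangle$. The definitions give
\begin{equation}\label{EQ4}
(y,x)=-\tau(\langle y,v\rangle)\quad\textup{for all}\; y\in H,\qquad (x,x)=-p\,\tau(c).
\end{equation}

{\bf Step 2: the isometry.} We extend $*$ and $\langle\ ,\ \rangle$ linearly over $\fS$. In $O\otimes_W\fS$, both $s-q$ and $s^{-1}-q$ divide $E=\Phi(q)-\Phi(s^{\pm1})$. We consider two cases.

{\bf Case 1: $\theta^2=1$.} We can choose $x$ with $(x,x)\in pW^\times$. If $F\perp\overline M$, this holds by Lemma \ref{L4}(2). Otherwise there exists $y\in M^{\theta^{-1}}=M^\theta$ with $(x,y)\in W^\times$, and one of $x$ and $x+py$ will do. Then $c$ is a unit by Equation (\ref{EQ4}). Let $w:=c^{-1}v$ and
$$\gamma(y):=y+(s^{-1}-q)^{-1}\langle y,v\rangle w.$$
The submodule $Ov$ is non-degenerate and $G$-stable. On its orthogonal complement $\gamma$ is the identity, and on $Ov$ it is the multiplication by
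$$\rho:=1+\frac{\varpi}{s^{-1}-q}=\frac{s-q}{s^{-1}-q}.$$
We have $\rho\rho^*=1$, and $G$ acts on $Ov$ through $O^\times$. Hence $\gamma$ is an isometry that commutes with $G$, as one checks after inverting $p$.

{\bf Case 2: $\theta^2\ne 1$.} The modules $M^\theta$ and $M^{\theta^{-1}}$ are totally isotropic. So $(x,x)=0$, and $F\not\perp\overline M$ by Lemma \ref{L4}(2). By Equation (\ref{EQ4}) there exists $w\in M^{\theta^{-1}}$ with $\langle w,v\rangle=1$. Then $L:=Ov\oplus Ow$ is unimodular and $G$-stable, so $H=L\oplus L^\perp$. The component in $Ow$ of $y\in H$ is $\langle y,v\rangle w$. Let $\gamma$ act as $s-q$ on $Ov$, as $(s^{-1}-q)^{-1}$ on $Ow$, and as the identity on $L^\perp$. It commutes with $G$. It is an isometry because the adjoint of $s-q$ is $s^{-1}-q$.

{\bf Step 3: the pole.} Let $\beta:=E/(s^{-1}-q)$. In both cases $w\in M\setminus\varpi M$, the map $E\gamma$ preserves $H_\fS$, and
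$$E\gamma(y)\equiv\langle y,v\rangle\beta w\pmod{EH_\fS}.$$
Let $\epsilon:O\otimes_W\fS\rightarrow R$ be the $\fS$-algebra homomorphism with $\epsilon(s^{-1})=\zeta$. As $s^{-1}\beta=q\beta+E$, we have $a\beta\equiv\epsilon(a)\beta$ modulo $E$ for all $a$. Since $H$ is unimodular, there exists $x_1\in H_\fS$ such that
$$(y,x_1)=\epsilon(\langle y,v\rangle)\quad\textup{in}\; R\qquad\textup{for all}\; y\in H_\fS.$$
With $x_2:=\beta w$, we get the congruence of Lemma \ref{L5}.

The value of $x_2$ at $u=0$ is $p(s^{-1}-1)^{-1}w\notin pH$. By Equation (\ref{EQ4}), the images of $x_1$ and $x$ in $\overline H$ have the same orthogonal complement, so $x_1$ reduces to a generator of $F$. Finally, in $R$ we have
$$(y,sx_1)=\epsilon(\langle s^{-1}y,v\rangle)=\zeta(y,x_1),\qquad (y,tx_1)=\epsilon(\langle y,tv\rangle)=\theta(t)(y,x_1).$$
These give the last two assertions.
\end{proof}

\begin{theorem}\label{T4}
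If the action is of cyclotomic type, then $(X,G)$ has a lift to $R_n$ on whose $2$-forms $s$ acts as $\zeta_{p^n}$.
\end{theorem}

\begin{proof}
We take $\gamma$ as in Proposition \ref{P2}. By Lemma \ref{L5} we write $\gamma=\alpha\circ\mu_{e,f}(E)$, with $\alpha$ an isometry of $H_\fS$. Let $\gamma_0$ be the isometry of $H_K$ obtained by setting $u=0$. As $e$ reduces to a generator of $F$, we have $\gamma_0^{-1}(H)=H'$. So by Equation (\ref{EQ1}),
$$\psi:=\varphi\circ\gamma_0^{-1}$$
is a bijective $\sigma$-linear isometry of $H$. It commutes with $G$.

Let $\varkappa:\fS\rightarrow\WW$ be the continuous $W$-algebra homomorphism that sends $u$ to the Teichm\"uller vector $[\zeta-1]$. Its composite with $\WW\rightarrow R$ is the reduction modulo $E$, and its composite with $\WW\rightarrow W$ is $u\mapsto 0$. Thus $\xi:=\varkappa(E)$ lies in $I$ and $\sigma(\xi)=p\eta$ with $\eta\in\WW$. The image of $\eta$ in $W$ is $1$, so $\eta$ is a unit.

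We keep the notation $e,f,\alpha$ for the base changes via $\varkappa$. Let $\Gamma$ be the base change of the endomorphism $E\gamma$ of $H_\fS$. We define
$$\widetilde\varphi:=\sigma(\xi)^{-1}(\psi\otimes\sigma)\circ\Gamma.$$
This map commutes with $G$, and its base change to $W$ is $\psi\circ\gamma_0=\varphi$. Let $\Psi:=(\psi\otimes\sigma)\circ\alpha$ and let $y\in\{e,f\}^\perp$. As $\Gamma$ sends $e$, $y$, $f$ to $\xi^2\alpha(e)$, $\xi\alpha(y)$, $\alpha(f)$, the map $\widetilde\varphi\circ\mu_{e,f}(p)^{-1}$ sends them to
$$\eta\Psi(e),\qquad\Psi(y),\qquad\eta^{-1}\Psi(f).$$
So it is a $\sigma$-linear isometry of $H_\WW$. Moreover, the line $Re=Rx_1$ is $G$-stable.

Proposition \ref{P1} now gives an equivariant formal deformation $\mathfrak X$ over $R$ on whose $2$-forms $s$ acts as $\zeta$. By duality, $s$ acts on $H^2(\mathfrak X,\mathcal O_{\mathfrak X})$ as $\zeta^{-1}\ne 1$. Hence the class of a $G$-invariant ample line bundle on $X$ maps to zero in $H^2(\mathfrak X,\mathcal O_{\mathfrak X})[\frac1p]$. A power of it extends by Fact \ref{F2}(2), so $\mathfrak X$ comes from a projective lift.
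\end{proof}

\section{Actions of invariant type. Part I: polarizations}\label{S6}

\begin{proposition}\label{P3}
Suppose that the action is of invariant type and $n\le 1$. If $(X,G)$ has no lift to $W$ on which $P$ is symplectic, then all of the following hold.

\medskip
{\bf (1)} The character $\theta$ is trivial and $X$ is supersingular.

\smallskip
{\bf (2)} The lattice $N^G\otimes\mathbb Z_p$ is $p$-modular.

\smallskip
{\bf (3)} The form on $\overline{H^G}$ has rank $2$.
\end{proposition}

\begin{proof}
Let $B:=(H^P)^\theta$. Every line in $B$ is $G$-stable and is fixed pointwise by $P$. So by Fact \ref{F2}(1) the hypothesis implies:

\medskip
{\bf ($\sharp$)} No isotropic lift of $F$ in $B$ is orthogonal to an ample class.

\medskip
We have $F\subset\overline B$ by Equation (\ref{EQ3}). If $\theta^2\ne 1$, then $B$ is totally isotropic. If $\theta^2=1$, then $F\not\perp\overline B$ by Equation (\ref{EQ3}), and Lemma \ref{L1} gives a hyperbolic pair $e,f$ in $B$ such that $e$ reduces to a generator of $F$. So $F$ always has an isotropic lift in $B$. If $\theta\ne 1$, this lift is orthogonal to $N^G$, which contradicts ($\sharp$). Thus $\theta=1$ and $B=H^G$.

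If $X$ has finite height, then the decomposition of Fact \ref{F1}(3) is $G$-stable and so $F\subset\overline{B\cap D}$. A lift of $F$ in $B\cap D$ is isotropic and orthogonal to $N$, which again contradicts ($\sharp$). So part (1) holds.

We write $B=We\oplus Wf\oplus C$ with $C$ orthogonal to $e$ and $f$. The averaging operator $\pi:=\frac{1}{|G|}\sum_{g\in G}g$ maps $H$ onto $B^\vee$. As $n\le 1$, we get $pB^\vee\subset B$ and $pC^\vee\subset C$. Let
$$\Lambda:=(B^\vee)^{\varphi=1}.$$
By Fact \ref{F1}(2), it is a $\mathbb Z_p$-lattice of full rank in $N^G\otimes\mathbb Q_p$. We have $\varphi^{-1}(B)=B_K\cap H'=Wp^{-1}e\oplus Wpf\oplus C$. Therefore
$$\Lambda\subset B^\vee\cap\varphi^{-1}(B^\vee)=We\oplus Wpf\oplus C^\vee.$$

Assume that there exists $h=ae+pbf+c\in\Lambda$ with $a,b\in W$ and $c\in C^\vee\setminus pC^\vee$. This condition depends only on $h$ modulo $p\Lambda$, so we can take $h\in N^G\otimes\mathbb Q$. By adding to $h$ a large multiple of $p$ times an invariant ample class, we can also assume that a positive multiple of $h$ is ample. Let $y\in C$ satisfy $(y,c)=1$. For $\nu\in W$, the vector
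$$x_\nu:=e+p\nu y-\tfrac12p^2\nu^2(y,y)f$$
spans an isotropic lift of $F$ in $B$, and
$$p^{-1}(x_\nu,h)=b+\nu-\tfrac12pa(y,y)\nu^2.$$
The right hand side has a zero in $W$ by Hensel's Lemma. This contradicts ($\sharp$). Thus
$$\Lambda\subset We\oplus Wpf\oplus pC^\vee=We+pB^\vee\subset B,$$
and in particular $\Lambda=B^{\varphi=1}=N^G\otimes\mathbb Z_p$.

By Fact \ref{F1}(2) we have $pH\subset pN_W^\vee\subset N_W$. As $\pi(N)\subset\Lambda$, applying $\pi$ gives $pB^\vee\subset\Lambda_W$. Also $\Lambda\not\subset pB^\vee$, because $\Lambda\cap pB^\vee=p\Lambda$. It follows that
$$\Lambda_W=We\oplus Wpf\oplus pC^\vee\qquad\textup{and}\qquad p\Lambda_W^\vee=We\oplus Wpf\oplus C\subset B.$$
Hence $p\Lambda^\vee\subset B^{\varphi=1}=\Lambda$, i.e., $C\subset pC^\vee$. We conclude that $C=pC^\vee$ and $p\Lambda^\vee=\Lambda$. So parts (2) and (3) hold.
\end{proof}

\begin{corollary}\label{C2}
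If $n=0$ and $(X,G)$ is not exceptional, then $(X,G)$ lifts to $W$.
\end{corollary}

\begin{proof}
For $n=0$ the action is of invariant type and $H^G$ is unimodular. So properties (1) and (3) of Proposition \ref{P3} would make $(X,G)$ exceptional.
\end{proof}

\section{Actions of invariant type. Part II: the wild case}\label{S7}

We now use the arithmetic of $N$ to show that the conclusions of Proposition \ref{P3} cannot all hold for a wild action.

If $n=1$ and $H_1$ is a $P$-stable unimodular sublattice of $H$, let $Q(H_1)$ be the quotient of $\overline{H_1^P}$ by the radical of its form. Let $Q:=Q(H)$.

\begin{proposition}\label{P4}
Suppose that the action is of invariant type and $n=1$.

\medskip
{\bf (1)} The pair $(X,P)$ has a symplectic lift to $W$, and $N_s\cong\Omega_p$ equivariantly.

\smallskip
{\bf (2)} For each $H_1$ as above, $\dim_kQ(H_1)\equiv\rk(H_1)\pmod p$.

\smallskip
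{\bf (3)} Either $p=3$ and $\dim_kQ=4$, or $p=5$ and $\dim_kQ=2$.
\end{proposition}

\begin{proof}
Assume that there is no symplectic lift to $W$. We apply Proposition \ref{P3} to $(X,P)$. Then $X$ is supersingular, so $N$ is unimodular at all primes other than $p$. The same holds for $N^s$ and $N_s$, as $s$ has order $p$. Let $r:=\rk(N^s)$. Dividing the form of $N^s$ by $p$ gives an even unimodular lattice of signature $(1,r-1)$. Thus $r\equiv 2\pmod 8$.

By Proposition \ref{P3}(3) we have
$$k^{r-2}\cong (H^s)^\vee/H^s\cong M^\vee/M.$$
As $s$ acts trivially on it, this module is a quotient of $M^\vee/(s-1)M^\vee$, which has length $\frac{22-r}{p-1}$. So $r-2\le\frac{22-r}{2}$, and therefore $r=2$ and $M$ is unimodular. Equation (\ref{EQ3}) and Fact \ref{F1}(2) give $M=N_s\otimes W$. Hence $N_s$ is an even, definite, unimodular lattice of rank $20$. No such lattice exists. So the lift exists, and part (1) holds by Lemma \ref{L2}.

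Lemma \ref{L2} also gives $p\le 7$ and $\rk(M)=\rk(N_s)$. By Fact \ref{F1}(1) we get $M^{\varphi=1}=N_s\otimes\mathbb Z_p$, and so $M=N_s\otimes W$ by Equation (\ref{EQ3}). Thus $M=(s-1)M^\vee$ by Equation (\ref{EQ2}).

The same identity holds for the orthogonal direct summand $M_1:=M\cap H_1$ of $M$. If $\rk(M_1)=(p-1)c$, then
$$(H_1^P)^\vee/H_1^P\cong M_1^\vee/M_1\cong k^c.$$
Therefore $\dim_kQ(H_1)=\rk(H_1^P)-c=\rk(H_1)-pc$. So part (2) holds.

For $H_1=H$ and $p=3,5,7$ we have $c=6,4,3$ and $\dim_kQ=4,2,1$ (respectively). By Equation (\ref{EQ3}), the image of $F$ in the non-degenerate space $Q$ is an isotropic line. Thus $\dim_kQ\ge 2$ and part (3) holds.
\end{proof}

\begin{corollary}\label{C3}
If the action is of invariant type, then $|P|\in\{1,3,5\}$.
\end{corollary}

\begin{proof}
We can assume that $n\ge 1$. Proposition \ref{P4} applied to $\langle s_0\rangle$ gives $p\in\{3,5\}$ and $N_{s_0}\cong\Omega_p$. As $\Phi(s)$ annihilates this lattice, $p^{n-1}(p-1)$ divides its rank, which is $12$ for $p=3$ and $16$ for $p=5$. So if $n\ge 2$, then $|P|=9$ and $s^3=s_0$, which Lemma \ref{L3} excludes.
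\end{proof}

\begin{theorem}\label{T5}
If the action is of invariant type and $n=1$, then $(X,G)$ lifts to $W$.
\end{theorem}

\begin{proof}
Assume that it does not. Then properties (1) to (3) of Proposition \ref{P3} hold, and $T\ne 1$ by Proposition \ref{P4}(1). As $T$ is tame, we have an orthogonal decomposition $H^P=H^G\oplus B_1$, and $\dim_kQ^T=2$.

Let $t\in T$ have prime order $l$. It is tame and symplectic, so $l\le 7$ and $\rk(H_t)=\rk(\Omega_l)$ by Fact \ref{F3}(2). The lattice $H_t$ is unimodular and $Q(H_t)=Q_t$. By Proposition \ref{P4}(2),
\begin{equation}\label{EQ5}
\dim_kQ_t\equiv\rk(\Omega_l)\pmod p,\qquad 0\le\dim_kQ_t\le\dim_kQ-2.
\end{equation}

{\bf Case 1: $p=5$.} Here $Q_t=0$. As $5$ divides none of $8$, $12$, and $18$, this contradicts Equation (\ref{EQ5}).

{\bf Case 2: $p=3$ and $|T|$ is odd.} By Fact \ref{F3}(2), each $t\in T\setminus\{1\}$ has order $5$ or $7$. If it has order $5$, then $\dim_kQ_t=1$ by Equation (\ref{EQ5}). This is impossible, because an isometry of odd order of a non-degenerate line is the identity. If it has order $7$, then $Q_t=0$. So $T$ acts trivially on $Q$, which contradicts $\dim_kQ^T=2<4$.

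{\bf Case 3: $p=3$ and $T$ contains an involution $t$.} Equation (\ref{EQ5}) gives $\dim_kQ_t=2$. The pair $(X,\langle t\rangle)$ is not exceptional, so it lifts to $W$ by Corollary \ref{C2}. The lift is symplectic as $t$ is tame. Thus $N_t\cong E_8(-2)$ by Lemma \ref{L2}. This lattice is unimodular at $3$, so $H_t=N_t\otimes W$.

The fixed lattice of an isometry of $E_8$ of order dividing $3$ is $E_8$, $E_6$, $A_2\oplus A_2$, $A_2$, or $0$ (see \cite{C}). Modulo $3$, their forms have ranks $8$, $5$, $2$, $1$, and $0$. Hence $(N_t)^s\cong A_2(-2)\oplus A_2(-2)$. In particular, $N^s/3N^s$ contains the plane with form $-x^2-y^2$, which is anisotropic over $\mathbb F_3$.

As $F\subset\overline{H^G}$, Lemma \ref{L4}(1) applies to $B_1$. So we have an orthogonal decomposition
$$N^s\otimes W=(N^G\otimes W)\oplus B_1.$$
The first summand is $3$-modular. The second satisfies $3B_1^\vee\subset B_1$, and its form has rank $\dim_kQ-2=2$ modulo $3$. Therefore $N^s$ is an even lattice of signature $(1,9)$ with discriminant group $(\mathbb Z/3\mathbb Z)^8$.

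An even lattice of signature $(1,r-1)$ with $r>2$ whose discriminant group is killed by an odd prime is determined by $r$ and that group (see \cite{RS}, Sect.\ 1). So $N^s\cong U\oplus E_8(-3)$, where $U$ is the hyperbolic plane. Thus the quotient of $N^s/3N^s$ by its radical is a hyperbolic plane. The anisotropic plane found above maps isometrically onto it, which is a contradiction.
\end{proof}

\section{Proofs of Theorems \ref{T1} and \ref{T2} and Corollary \ref{C1}}\label{S8}

{\bf Proof of Theorem \ref{T2}(1) and (3).} If the action is of cyclotomic type, then both parts hold by Theorem \ref{T4}. If it is of invariant type, then $|P|\in\{1,3,5\}$ by Corollary \ref{C3}, so part (3) does not apply. In this case part (1) holds by Corollary \ref{C2} if $n=0$ and by Theorem \ref{T5} if $n=1$.

\smallskip
{\bf Proof of Theorem \ref{T2}(2).} A lift of a tame symplectic action is symplectic. Its generic fiber is defined over a finitely generated field, which we embed in $\mathbb C$. On the resulting complex surface, $G$ fixes a non-zero $2$-form, its conjugate, and an ample class. So the invariants of $G$ in $H^2$ have dimension at least $3$. By smooth proper base change this dimension is $\dim H^2_{\textup{\'et}}(X,\mathbb Q_l)^G=\rk(N^G)\le 2$, a contradiction.

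\smallskip
{\bf Proof of Theorem \ref{T1} and Corollary \ref{C1}.} A finite cyclic group has the form $P\times T$, and it does not give an exceptional pair by Fact \ref{F3}(2). So Theorem \ref{T1} follows from Theorem \ref{T2}(1). Corollary \ref{C1} follows by passing from the generic fiber to $\mathbb C$ as in the previous paragraph.

\section{Examples}\label{S9}

The first two examples use well-known actions (see \cite{DK2} and \cite{DK3}) to show that both hypotheses on the $p$-Sylow subgroup are needed. The third concerns the ring.

\begin{ex}\normalfont\label{EX1}
Let $p=11$ and let $X$ be the elliptic K3 surface $y^2=x^3+z^{11}-z$. Let $b\in\mathbb F_{11}^\times$ have order $5$. The automorphisms $z\mapsto z+1$ and $(x,y,z)\mapsto(b^2x,b^3y,bz)$ generate a non-abelian group of order $55$, whose $11$-Sylow subgroup is cyclic and normal. On a lift, the commutator subgroup would be symplectic of order $11$, which Fact \ref{F3}(1) forbids. So this group does not lift, although all its proper subgroups do by Theorem \ref{T1}.
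\end{ex}

\begin{ex}\normalfont\label{EX2}
Let $p=3$ and let $X$ be the Fermat quartic. The group $\textup{PGU}_4(3)$ acts faithfully on $X$ and contains $(\mathbb Z/3\mathbb Z)^4$. On a lift of this abelian group, the symplectic subgroup would contain $(\mathbb Z/3\mathbb Z)^3$. That group is not among the abelian symplectic groups classified in \cite{Ni}, so there is no lift.
\end{ex}

\begin{ex}\normalfont\label{EX3}
Let $p=3$ and let $X$ be the minimal elliptic surface
$$y^2=x^3-x+b(z),\qquad b(z):=-z^7+z^5+z^4-z^2.$$
Its fibers over the affine line are smooth. With $z':=z^{-1}$, its equation at infinity is $y^2=x^3-z'^8x+z'^{12}b(1/z')$. The last term has valuation $5$, so this equation is minimal and $X$ is a K3 surface. As $b(z+1)-b(z)=z^2-z^6$, the rule
$$s(x,y,z):=(x+z^2,y,z+1)$$
defines an automorphism of $X$. Its cube is $x\mapsto x+2$, so it has order $9$.

By Theorem \ref{T1}, $(X,\langle s\rangle)$ lifts to $R_2$. By Lemma \ref{L3}, $s^3$ is not symplectic on any lift. So $s$ acts on the $2$-forms of every lift by a root of unity of order $9$, and the pair lifts to $R$ if and only if $R$ contains $R_2$. Similarly, by Fact \ref{F3}(1), an automorphism of order $11$ in characteristic $11$ lifts to $R$ if and only if $R$ contains $R_1$.
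\end{ex}

\end{document}
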